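\documentclass[a4paper,11pt,reqno]{amsart}

\usepackage[margin=1in,includehead,includefoot]{geometry}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern,microtype}
\usepackage{mathtools,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\newcommand{\defi}[1]{\emph{#1}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\seq}{\subseteq}
\newcommand{\cart}{\mathbin{\square}}
\setlist[enumerate]{label=(\roman*),leftmargin=10mm,noitemsep,topsep=3pt}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\title{Flip graphs of large planar point sets are Hamiltonian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The nodes of the flip graph~$\cG(P)$ of a planar point set~$P$ are the triangulations of~$P$, and two of them are adjacent if they differ in a single edge.
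For points in convex position this is the graph of the associahedron, which Lucas showed in 1987 to have a Hamilton cycle.
We prove that $\cG(P)$ has a Hamilton cycle for \emph{every} sufficiently large point set~$P$ in general position.
In fact, $\cG(P)$ has a Hamilton path between any two nodes, and a cycle of every length from~4 up to the number of triangulations of~$P$.
The convex case of the last statement proves, in an exact form, a conjecture of Acharya, M\"utze, and Verciani on the cycle spectrum of the associahedron.
We derive these results from a general criterion for graphs defined by local moves, which assumes no regularity, symmetry, expansion or recursive structure.
The criterion also shows that the twist graph of 3-colored triangulations of a large polygon is Hamiltonian, as conjectured by the same authors.
\end{abstract}

\maketitle

\section{Introduction}

Flips between triangulations are among the most basic operations in discrete and computational geometry.
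Let $P$ be a set of $N$ points in the plane in \defi{general position}, i.e., with no three points on a line.
A \defi{triangulation} of~$P$ is a maximal set of non-crossing straight-line edges between points of~$P$.
If two of its triangles form a convex quadrangle, then exchanging the diagonal of this quadrangle for the other one is called a \defi{flip}.
The \defi{flip graph}~$\cG(P)$ has a node for every triangulation of~$P$ and an edge for every flip.
If $P$ is in convex position, then $\cG(P)$ is the graph~$\cG_N$ of the \defi{associahedron}.

Many properties of~$\cG(P)$ are understood for arbitrary~$P$.
Lawson~\cite{Law72} proved that the graph is connected.
Hurtado, Noy, and Urrutia~\cite{HNU99} showed that its diameter can be quadratic in~$N$, and that all degrees are at least $\lceil N/2-2\rceil$, which is tight.
Wagner and Welzl~\cite{WW22} strengthened the latter bound by proving that $\cG(P)$ is $\lceil N/2-2\rceil$-connected.
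Computing distances in~$\cG(P)$ is NP-hard~\cite{LP15,Pil14}, even for points in convex position~\cite{Dor26}.

In this paper we consider Hamiltonicity.
A Hamilton cycle in~$\cG(P)$ is a cyclic \defi{Gray code} for the triangulations of~$P$: it lists each of them once, with a single flip in every step; see~\cite{Mut23} for a survey of such listings.
Lucas~\cite{Luc87} constructed a Hamilton cycle in~$\cG_N$ for all $N\geq 5$, and Hurtado and Noy~\cite{HN99} found a simpler construction.
More recently, Acharya, M\"utze, and Verciani~\cite{AMV24} obtained Hamilton cycles in many subgraphs of~$\cG_N$, defined by coloring the points red and blue and forbidding monochromatic triangles.
All of these proofs use induction on the size of the polygon, and they depend on convex position.

\subsection{Arbitrary point sets}

Without convexity, the flip graph is in general neither regular nor the graph of a polytope.
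To the best of our knowledge, it has been open whether it has even a Hamilton path for all large point sets.
The results of~\cite{WW22} and Fleischner's theorem~\cite{Fle74} only give a listing with up to two flips per step.
Moreover, for the related flip graphs of non-crossing matchings the answer is often negative, even in convex position~\cite{BDK26}.

A graph is \defi{Hamilton-connected} if any two distinct nodes are the ends of a Hamilton path.
Our main result is the following.

\begin{theorem}
\label{thm:ham}
There is an integer~$N_0$ such that for any set~$P$ of $N\geq N_0$ points in general position in the plane, the graph~$\cG(P)$ is Hamilton-connected.
In particular, $\cG(P)$ has a Hamilton cycle.
\end{theorem}

Neither assumption on~$P$ can be dropped.
The tight examples from~\cite{HNU99} include a set of six points whose flip graph has a node of degree~1.
Furthermore, if we place $a\geq 2$ points on a line and $b\geq 2$ points on a parallel line, then we obtain the flip graph of $(a-1,b-1)$-combinations under adjacent transpositions, which also has nodes of degree~1; cf.~\cite[Thm.~3]{AMV24}.
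The value of~$N_0$ that results from our proof is computable but enormous, and the proof does not yield an efficient algorithm.

\subsection{Cycles of all lengths}

The \defi{cycle spectrum} of a graph is the set of lengths of its cycles.
Acharya, M\"utze, and Verciani~\cite{AMV24} conjectured that the size of the cycle spectrum of~$\cG_N$ is a $(1-o(1))$-fraction of the number of nodes.
We determine the cycle spectrum exactly, and we do so for all large point sets.

\begin{theorem}
\label{thm:spectrum}
For any sufficiently large point set~$P$ in general position in the plane, $\cG(P)$ has a cycle of length~$\lambda$ if and only if $\lambda\geq 4$ and $\lambda$ is at most the number of triangulations of~$P$.
In particular, for large~$N$ the cycle spectrum of~$\cG_N$ is $\big\{4,5,\ldots,\frac{1}{N-1}\binom{2N-4}{N-2}\big\}$.
\end{theorem}

Both results survive if linearly many edges are prescribed.
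For a set~$E$ of non-crossing edges on~$P$, let $\cG(P,E)$ be the subgraph of~$\cG(P)$ induced by the triangulations that contain~$E$.

\begin{theorem}
\label{thm:constr}
Let $N$ be sufficiently large, let $P$ be a set of $N$ points in general position in the plane, and let $E$ be a set of at most $N/100$ non-crossing edges on~$P$.
Then $\cG(P,E)$ is Hamilton-connected, and it has a cycle of every length from~4 up to its number of nodes.
\end{theorem}

\subsection{Three colors}

Color the corners of a convex $N$-gon periodically red, blue and green, and call a triangulation \defi{colorful} if each of its triangles sees all three colors.
Colorful triangulations exist whenever $N\not\equiv 1\pmod 3$.
A triangle with three neighboring triangles forms a hexagon with them, and a \defi{twist} retriangulates this hexagon using the inner triangle on the other three corners.
The graph~$\cH_N$ of colorful triangulations under twists was introduced in~\cite{AMV24}.
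It is connected if $N$ is divisible by~3~\cite{AMV24}, and also if $N\equiv 2\pmod 3$ and $N\geq 14$, by a result of Debrohim, Sasaki, and Nunes~\cite{DSN26}.
It was conjectured in~\cite{AMV24} that $\cH_N$ has a Hamilton cycle for all multiples $N\geq 9$ of~3.
We confirm this for large~$N$.

\begin{theorem}
\label{thm:twist}
For any sufficiently large $N\not\equiv 1\pmod 3$, the graph~$\cH_N$ is Hamilton-connected.
\end{theorem}

\subsection{A general criterion}
\label{sec:criterion}

All of these theorems follow from one statement about local moves.
A \defi{flip system} consists of a finite set of \defi{tiles}, a nonempty family of sets of tiles called \defi{states}, a family of moves, and a family of sites, as follows.

A \defi{move} is an unordered pair $m=\{A,B\}$ of disjoint nonempty sets of tiles.
If a state~$T$ contains~$A$, then we say that $m$ is \defi{available} in~$T$ and \defi{uses} the tiles of~$A$.
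In this case we require that $B\cap T=\emptyset$ and that $Tm:=(T\setminus A)\cup B$ is a state.
The \defi{flip graph} of the system has the states as nodes and the pairs $\{T,Tm\}$ as edges.

A \defi{site} is a connected non-bipartite graph~$H$ whose vertices are sets of tiles, such that $\{X\setminus X',X'\setminus X\}$ is a move for every edge~$\{X,X'\}$ of~$H$.
If a state~$T$ contains a vertex~$X$ of~$H$, then $H$ is \defi{available} in~$T$ and \defi{uses} the tiles of~$X$.
We will see in Lemma~\ref{lem:subst} that $X$ is unique.
In our applications the tiles are triangles, and a site is the flip graph of a small region.

A flip system is \defi{$(K,N)$-rich} if it has the following properties:
\begin{enumerate}[label=(R\arabic*),leftmargin=12mm]
\item Every state has at most $KN$ tiles, and both sets of every move have at most $K$ tiles. Every site has at most $K$ vertices, each consisting of at most $K$ tiles.
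\item In every state, each tile is used by at most $K$ available moves and by at most $K$ available sites.
\item In every state, at least $N/K$ sites are available.
\end{enumerate}

\begin{theorem}
\label{thm:general}
For any integer~$K$ there is an integer~$N_1$ such that the following holds for all $N\geq N_1$.
If the flip graph~$G$ of a $(K,N)$-rich flip system is connected, then it is Hamilton-connected.
Furthermore, if a site that is available in some state has a cycle of odd length~$g$, then $G$ has cycles of all even lengths from~4 and of all odd lengths from~$g$ up to its number of nodes.
\end{theorem}

The proof uses the absorption method of R\"odl, Ruci\'nski, and Szemer\'edi~\cite{RRS06}.
A site and a few independent moves generate a \emph{block}, which is the product of a non-bipartite graph and a hypercube.
Any few pairs of nodes in a block can be joined by disjoint paths that cover the block, regardless of parity.
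We choose a sparse, evenly distributed family of disjoint blocks, and we join them by two spanning trees.
We then cover all other nodes by paths that begin and end at blocks.
This is possible because the degrees in~$G$, which may differ by a constant factor globally, are almost equal at nearby nodes.
One tree provides connectivity and the other one corrects parities, so we obtain an Euler tour, which expands to a Hamilton cycle.
The geometric part of the proof shows that \emph{every} triangulation has linearly many small regions that can be retriangulated so as to contain a triangulated convex pentagon.

Several ingredients come from earlier work.
Gluing hypercubes along a spanning tree of small degree is the strategy of~\cite{AMV24}.
There, however, the hypercubes partition the flip graph, and we have no such partition.
The blocks are chosen by a single round of R\"odl's nibble~\cite{Rod85}.
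Combining an absorber with a cover of an almost regular remainder by long paths is an established scheme for expanders; see~\cite{CJMM25} and in particular the theorem of Brada\v{c} and Janzer~\cite{BJ26} on regular sublinear expanders.
Lemma~\ref{lem:matching} is a variant of exchange arguments of Win~\cite{Win89} and of Ellingham and Zha~\cite{EZ00}.
Independent flips are also used in~\cite{WW22} to produce many disjoint paths, and the role of empty pentagons as the source of odd cycles was identified by Eppstein~\cite{Epp10}.

\subsection{Outline of this paper}

Section~\ref{sec:prelim} contains the tools that we need.
In Section~\ref{sec:local} we describe the local structure of rich flip systems, and in Section~\ref{sec:absorber} we build the absorber and the path cover.
Theorem~\ref{thm:general} is proved in Section~\ref{sec:general}.
We deduce Theorems~\ref{thm:ham}--\ref{thm:constr} in Section~\ref{sec:points}, and Theorem~\ref{thm:twist} in Section~\ref{sec:twist}.
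Section~\ref{sec:open} lists some open questions.

\section{Preliminaries}
\label{sec:prelim}

\subsection{Products with hypercubes}

We write $v(G)$ for the number of vertices of a graph~$G$, and $Q_d$ for the hypercube on the bitstrings of length~$d$.
The \defi{parity} of a bitstring is the parity of its number of~1s.
In the Cartesian product $H\cart Q_d$, the copy $\{h\}\times Q_d$ of the hypercube is the \defi{fiber} of the vertex~$h$ of~$H$.
Given distinct vertices $a_1,b_1,\ldots,a_j,b_j$ of a graph, a \defi{spanning linkage} of the pairs~$(a_i,b_i)$ is a partition of the vertex set into $j$ paths, the $i$th of which has the ends~$a_i$ and~$b_i$.

\begin{lemma}[\cite{DGK05,GD08}]
\label{lem:cube}
Let $1\leq j<d/2$, and let $a_1,b_1,\ldots,a_j,b_j$ be distinct vertices of~$Q_d$ such that $a_i$ and~$b_i$ have opposite parity for all~$i$.
Then these pairs have a spanning linkage.
\end{lemma}

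A non-bipartite factor removes the parity condition.

\begin{lemma}
\label{lem:link}
Let $H$ be a connected non-bipartite graph with at most $K$ vertices, and let $j\geq 1$ and $d\geq 10Kj$.
Then any $j$ pairs formed by $2j$ distinct vertices of $H\cart Q_d$ have a spanning linkage.
\end{lemma}

\begin{proof}
Any two vertices of~$H$, possibly equal, are joined by walks of both parities that visit all vertices and have length less than~$4K$.
Indeed, we can walk around a spanning tree, continue along a path to the target, and insert an odd cycle if necessary.

For each given pair $(h,x),(h',x')$ we choose such a walk $h=h_0,\ldots,h_t=h'$, where $t$ is even if and only if $x$ and~$x'$ have opposite parity.
We put $x_0:=x$ and $x_{t+1}:=x'$, and we choose bitstrings $x_1,\ldots,x_t$ so that the parities alternate along $x_0,\ldots,x_{t+1}$.
As $2^{d-1}\geq 4Kj+2j$, we can ensure that the new bitstrings chosen for all pairs are distinct, and different from the bitstrings of the $2j$ given vertices.
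For $r=0,\ldots,t$ we assign the pair $(x_r,x_{r+1})$ to the fiber of~$h_r$.

Every fiber receives at least one and at most $4Kj<d/2$ pairs.
Their entries are distinct, and each pair has opposite parities, so Lemma~\ref{lem:cube} gives a spanning linkage in every fiber.
The edges $\{(h_{r-1},x_r),(h_r,x_r)\}$, $r=1,\ldots,t$, join these paths to the desired spanning linkage.
\end{proof}

\begin{lemma}
\label{lem:lengths}
Let $d\geq 2$, and let $H$ be a graph with a cycle of odd length~$g\leq 2^d$.
\begin{enumerate}
\item $H\cart Q_d$ has cycles of all even lengths from~4 to~$2^d$ and of all odd lengths from~$g$ to~$2^d$.
\item $H\cart Q_d$ has two vertices that are joined by paths of all lengths from~$g$ to~$2^d$.
\end{enumerate}
\end{lemma}

\begin{proof}
The hypercube has a spanning ladder, namely the product of an edge with a Hamilton path of~$Q_{d-1}$.
The ends~$a,b$ of its first rung are joined by paths of all odd lengths from~1 to~$2^d-1$, which gives the even cycles.
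Let $C$ be the odd cycle in~$H$, and let $\{h,h'\}$ be one of its edges.
The product of this edge with a Hamilton path of~$Q_d$ starting at~$a$ is a ladder whose first rung lies on the cycle $C\times\{a\}$.
Replacing this rung by paths in the ladder gives the odd cycles.
For~(ii), go from $(h,a)$ to $(h,b)$ in the fiber of~$h$ along a path of any odd length, and continue to $(h',b)$ along $C\times\{b\}$, using either 1 or $g-1$ edges.
\end{proof}

\subsection{Spanning trees formed by matchings}

\begin{lemma}
\label{lem:matching}
Let $\Delta>0$, and let $\Gamma$ be a graph with all degrees at most~$\Delta$ whose vertex set is partitioned into classes.
Suppose that at least $4\Delta$ edges leave the union of any nonempty proper subfamily of the classes.
Then $\Gamma$ has a matching that becomes a spanning tree when every class is contracted to a single vertex.
\end{lemma}

\begin{proof}
Call a matching \defi{acyclic} if it becomes a forest after the contraction.
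Its \defi{parts} are the unions of classes that correspond to the components of this forest, including isolated vertices.
A matching \defi{spans} a union~$Z$ of classes if it lies in~$Z$ and becomes a spanning tree on these classes.
Let $M$ be a largest acyclic matching, and suppose that it has $c\geq 2$ parts.

For $M'\seq M$, let $S$ be the set of ends of the edges in~$M'$.
The matching $M\setminus M'$ has $c+|M'|$ parts, and each of them is spanned by a matching that avoids~$S$.
We call $M'$ \defi{good} if for every part~$Z$ of $M\setminus M'$ and every $v\in Z\setminus S$, the set~$Z$ is spanned by a matching that avoids $S\cup\{v\}$.
Clearly $M$ itself is good.
Fix an inclusion-minimal good set~$M'$.

We claim that every edge $\{x,y\}$ between different parts of $M\setminus M'$ meets~$S$.
Suppose that $x,y\notin S$.
As $M'$ is good, every part of $M\setminus M'$ is spanned by a matching that avoids $S\cup\{x,y\}$.
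If $x$ and~$y$ lie in different parts of~$M$, then these matchings, $M'$ and $\{x,y\}$ together form an acyclic matching larger than~$M$, which is impossible.
Otherwise, in the forest that $M'$ forms on the parts of $M\setminus M'$, there is a path from the part of~$x$ to the part of~$y$.
Let $M''\neq\emptyset$ be its edge set.
We show that $M'\setminus M''$ is good, contradicting minimality.
The parts along the path merge into one part~$Z$, and the condition remains true for all other parts.
Consider a vertex $v\in Z$ that is not covered by $M'\setminus M''$.
If $v\notin S$, then we span~$Z$ by $M''$ together with matchings that span the merged parts and avoid $S\cup\{v\}$.
Otherwise, $v$ is an end of an edge $e\in M''$.
Then we span~$Z$ by $M''\setminus\{e\}$ and $\{x,y\}$, together with matchings that span the merged parts and avoid $S\cup\{x,y\}$.
This proves the claim.

By the claim, at most $\Delta|S|=2\Delta|M'|$ edges join different parts of $M\setminus M'$.
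By assumption there are at least $4\Delta(c+|M'|)/2$ such edges, a contradiction.
\end{proof}

\subsection{Probabilistic tools}

We use the \defi{local lemma}~\cite[Cor.~5.1.2]{AS16} in the following form.
Consider finitely many events determined by independent random variables.
If each event has probability at most~$q$ and shares variables with at most $D$ other events, where $\mathrm{e}q(D+1)\leq 1$, then with positive probability none of them occurs.
We also need a standard consequence of Talagrand's inequality.

\begin{lemma}[{\cite[Thm.~2.29]{JLR00}}]
\label{lem:talagrand}
Let $Z$ be a function of finitely many independent random variables, such that changing one variable changes~$Z$ by at most~$c$.
Suppose that whenever $Z\geq z$ for some~$z$, there are at most $r$ variables whose values already imply $Z\geq z$.
If $\mu$ is a median of~$Z$, then $\Pr(|Z-\mu|\geq t)\leq 4\exp(-t^2/(4c^2r))$ for all $t\geq 0$.
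Consequently, $|\mathbb{E}Z-\mu|=\cO(c\sqrt{r})$.
\end{lemma}

\subsection{Point sets}

A polygon with corners in~$P$ is \defi{empty} if its interior contains no point of~$P$.
We use the following four known results.

\begin{lemma}[\cite{LL86,DGR93}]
\label{lem:conn}
For any point set~$P$ in general position and any set~$E$ of non-crossing edges on~$P$, the graph~$\cG(P,E)$ is connected.
\end{lemma}

\begin{lemma}[\cite{Har78}]
\label{lem:harborth}
Any set of at least 10 points in general position contains the corners of an empty convex pentagon.
\end{lemma}

\begin{lemma}[\cite{LT80}]
\label{lem:sep}
There is an integer~$K_0$ such that every planar graph with $n$ vertices has a set of at most $n/1000$ vertices whose removal leaves only components with at most $K_0$ vertices.
\end{lemma}

\begin{lemma}[{trapezoidal decomposition, \cite[Lem.~6.2]{BCKO08}}]
\label{lem:trap}
For any set~$E$ of non-crossing edges on~$P$, the convex hull of~$P$ can be covered by at most $3|E|+1$ closed convex cells whose interiors are disjoint from all edges of~$E$.
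\end{lemma}

\section{The local structure of rich flip systems}
\label{sec:local}

In Sections~\ref{sec:local}--\ref{sec:general}, $G$ is the flip graph of a $(K,N)$-rich flip system, and we assume that $G$ is connected.
The integer~$K$ is fixed and $N$ is large.
All asymptotic estimates depend only on~$K$; in particular, they are uniform over all nodes of~$G$.
We fix the constants listed in Table~\ref{tab:const}.

\begin{table}[h!]
\caption{Constants used in Sections~\ref{sec:local}--\ref{sec:general}.}
\label{tab:const}
\begin{tabular}{ll}
\bf Constant & \bf Role \\ \hline
$k:=32K^5$ & number of ports of each type in a block \\
$d:=30Kk$ & dimension of the hypercube factor of a block \\
$s:=K2^d$ & upper bound for the size of a block \\
$p:=1/(100s^2)$ & density of the nodes covered by the chosen blocks \\
$\varepsilon:=sp^2$ & order of the error in this density \\
$\rho:=pk/s$ & order of the density of ports \\
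\end{tabular}
\end{table}

\subsection{Degrees and translates}

It is convenient to regard a move $\{A,B\}$ as the graph with a single edge between~$A$ and~$B$.

\begin{lemma}
\label{lem:subst}
Let $H$ be a site or a move, and let $X$ be a vertex of~$H$ that is contained in a state~$T$.
Then every vertex~$X'$ of~$H$ is disjoint from $T\setminus X$, and $(T\setminus X)\cup X'$ is a state.
Furthermore, $X$ is the only vertex of~$H$ contained in~$T$.
\end{lemma}

\begin{proof}
If $X'$ is adjacent to~$X$, then the first statement follows by applying the move $\{X\setminus X',X'\setminus X\}$ to~$T$.
The resulting state~$T'$ satisfies $T'\setminus X'=T\setminus X$, so the general case follows by induction along a path in~$H$.
If also $X'\seq T$, then the first statement gives $X'\seq X$, and by symmetry $X'=X$.
\end{proof}

Distinct moves lead to distinct neighbors, so $\deg(T)$ is the number of moves available in~$T$.
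Let $\sigma(T)$ be the number of sites available in~$T$.

\begin{lemma}
\label{lem:deg}
For every node~$T$, both $\deg(T)$ and $\sigma(T)$ lie between $N/K^2$ and $K^2N$.
Along an edge of~$G$, both numbers change by at most~$K^2$.
\end{lemma}

\begin{proof}
The upper bounds follow from (R1) and~(R2), and the lower bound for~$\sigma(T)$ from~(R3).
For every available site we can select an available move that uses only tiles used by this site.
By~(R2), each move is selected at most $K$ times, so $\deg(T)\geq N/K^2$.
Finally, if $T$ and~$T'$ are adjacent, then a move or site that is available in~$T$ is also available in~$T'$, unless it uses one of the at most $K$ tiles of $T\setminus T'$.
\end{proof}

Let $\pi$ be a walk in~$G$.
A move~$m$ \defi{translates}~$\pi$ if one of its two sets is contained in all nodes of~$\pi$.
Such a move commutes with the moves along~$\pi$.
Hence applying $m$ to every node of~$\pi$ gives another walk~$\pi m$, which we call a \defi{translate} of~$\pi$.

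\begin{lemma}
\label{lem:translate}
Let $\pi$ be a walk with at most four nodes, and let $T$ be one of them.
All but $\cO(1)$ of the moves available in~$T$ translate~$\pi$.
The translates by distinct moves are node-disjoint.
\end{lemma}

\begin{proof}
All but $\cO(1)$ tiles of~$T$ belong to all nodes of~$\pi$, so the first statement follows from~(R2).
Let $m=\{A,B\}$ and $m'=\{A',B'\}$ be moves such that $A$ and~$A'$ are contained in all nodes of~$\pi$.
Then $B$ and~$B'$ are disjoint from all nodes of~$\pi$.
Suppose that $T_1m=T_2m'$ for nodes $T_1,T_2$ of~$\pi$.
The set~$A$ is contained in~$T_2$ and disjoint from~$T_2m'$, so $A\seq A'$.
The set~$B$ is disjoint from~$T_2$ and contained in~$T_2m'$, so $B\seq B'$.
By symmetry, $m=m'$.
\end{proof}

\subsection{Blocks}
\label{sec:blocks}

Suppose that a site~$H$ and moves $m_1,\ldots,m_d$ are available in a state~$T$, and that they use pairwise disjoint sets of tiles.
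By Lemma~\ref{lem:subst}, each of these $d+1$ sets can be replaced, independently of the others, by any vertex of the corresponding site or move, and different choices give different states.
This yields a subgraph of~$G$ isomorphic to $H\cart Q_d$.
We call this subgraph, together with the data~$H$ and $\{m_1,\ldots,m_d\}$, a \defi{block}.
It has between $2^d$ and $s$ nodes.
In each of its nodes, $H,m_1,\ldots,m_d$ are available, use disjoint sets of tiles, and generate the same block.
We write $b(T)$ for the number of blocks that contain~$T$.

\begin{lemma}
\label{lem:count}
We have $b(T)=\Theta(N^{d+1})$ for all nodes~$T$.
Two distinct nodes $T,T'$ lie in $\cO(N^d)$ common blocks.
If they lie in at least one common block, then $b(T')=(1+o(1))b(T)$.
\end{lemma}

\begin{proof}
To specify a block containing~$T$, we choose the site and then the $d$ moves one after the other.
By~(R2), only $\cO(1)$ moves are excluded in each step, so
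\[ b(T)=(1+o(1))\,\sigma(T)\deg(T)^d/d!. \]
The first and the last statement now follow from Lemma~\ref{lem:deg}.
For the second statement, we may assume by symmetry that there is a tile in $T\setminus T'$.
In any common block, this tile is used in~$T$ by the site or by one of the moves.
There are $\cO(1)$ choices for this site or move, and $\cO(N^d)$ choices for the remaining data.
\end{proof}

\section{The absorber}
\label{sec:absorber}

\subsection{Choosing the blocks}

A \defi{marked block} is a block together with five disjoint sets of $k$ of its nodes, called its \defi{ports} of \defi{type} $1,\ldots,5$.

\begin{lemma}
\label{lem:pack}
There is a constant $\eta=\eta(K)>0$ such that for any set~$S$ of at most $s$ nodes, there is a family of node-disjoint marked blocks avoiding~$S$ with the following properties.
Here $W$ is the set of all nodes of these blocks, $W_i\seq W$ is the set of their ports of type~$i$, and $i\in\{1,\ldots,5\}$ is arbitrary.
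\begin{enumerate}
\item Every node~$v$ of~$G$ has between $(p-3\varepsilon)\deg(v)$ and $(p+3\varepsilon)\deg(v)$ neighbors in~$W$.
\item Every node~$v$ of~$G$ has between $\frac12\rho\deg(v)$ and $2K\rho\deg(v)$ neighbors in~$W_i$.
\item Every walk in~$G$ with at most four nodes has at least $\eta N$ translates that lie in~$W_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
In every block~$Y$ we fix a node~$T_Y$, and we distribute the weight $p/b(T_Y)$ equally among all markings of~$Y$.
We \defi{select} each marked block independently, with probability equal to its weight.
A selected marked block is \defi{kept} if it shares no node with another selected one, and it is \defi{discarded} otherwise.
For the moment we ignore~$S$, and we define $W$ and~$W_i$ by the kept blocks.

We first estimate probabilities.
In a uniformly random marking of~$Y$, a given node is a port of type~$i$ with probability $k/v(Y)$, which lies between $k/s$ and $Kk/s$.
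Hence Lemma~\ref{lem:count} shows the following for any two distinct nodes~$u,v$:
\begin{enumerate}[label=(\alph*)]
\item the marked blocks that contain~$v$ have total weight $p+o(1)$;
\item those in which $v$ is a port of type~$i$ have total weight between $\rho-o(1)$ and $K\rho+o(1)$;
\item those that contain both $u$ and~$v$ have total weight~$o(1)$.
\end{enumerate}
By~(a), a marked block, conditioned on being selected, is discarded with probability at most $sp+o(1)$, and we have $sp\leq 1/100$.
As every node lies in at most one kept block, we obtain
\begin{equation}
\label{eq:single}
|\Pr(v\in W)-p|\leq 2\varepsilon \quad\text{and}\quad 0.9\rho\leq\Pr(v\in W_i)\leq 1.1K\rho.
\end{equation}

Now let $U$ be a set of at most four nodes.
Consider the tuples $(Y_u)_{u\in U}$ of pairwise disjoint marked blocks in which $u$ is a port of type~$i$ of~$Y_u$.
We build such a tuple one entry at a time, where $Y_u$ has to avoid the earlier entries and $U\setminus\{u\}$.
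By (b) and~(c), the options for each entry have total weight at least $\rho-o(1)$.
Conditioned on all entries of a tuple being selected, they are all kept with probability at least $1-4sp-o(1)\geq 1/2$.
For different tuples, the events that all entries are kept are mutually exclusive.
Therefore,
\begin{equation}
\label{eq:four}
\Pr(U\seq W_i)\geq \rho^4/3.
\end{equation}

Next we prove concentration.
Let $\cU$ be a nonempty family of at most $K^2N$ pairwise disjoint sets, each with at most four nodes, and let $Z$ count the sets of~$\cU$ that are contained in~$W_i$.
We have $Z=Z_1-Z_2$, where $Z_1$ counts the sets in which every node is a port of type~$i$ of some selected block, and $Z_2$ counts those among them that meet a discarded block.
Both $Z_1$ and~$Z_2$ can only increase when we select an additional marked block~$Y$.
A set that is newly counted must meet~$Y$, or one of the at most $s$ previously kept blocks that intersect~$Y$.
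So the increase is at most $s+s^2$.
Moreover, for every set that is counted, this fact is certified by at most six selected blocks.
Lemma~\ref{lem:talagrand}, applied to $Z_1$ and~$Z_2$ with $c=s+s^2$ and $r=6K^2N$, yields
\begin{equation}
\label{eq:conc}
\Pr\big(|Z-\mathbb{E}Z|>N^{2/3}\big)\leq \exp\big(-\Omega(N^{1/3})\big).
\end{equation}
The same argument applies to~$W$ instead of~$W_i$, if we replace `port of type~$i$' by `node'.

For every node~$v$, we consider the family~$\cU$ of the neighbors of~$v$ (as singletons), and for every walk with at most four nodes that starts at~$v$, the family of the node sets of its translates.
These families satisfy our assumptions by Lemmas~\ref{lem:deg} and~\ref{lem:translate}.
For each of them and each of the sets $W,W_1,\ldots,W_5$, we declare the event in~\eqref{eq:conc} to be bad.
This associates $N^{\cO(1)}$ bad events with~$v$, and they depend only on marked blocks within distance~$\cO(1)$ of~$v$.
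As all degrees are~$\cO(N)$, every bad event shares variables with $N^{\cO(1)}$ others.
By the local lemma, there is an outcome without bad events.

Finally, we remove the at most $s$ kept blocks that meet~$S$, which changes every count by at most~$s^2$.
Properties (i)--(iii) now follow from \eqref{eq:single} and~\eqref{eq:four}, with $\eta:=\rho^4/(4K^2)$.
\end{proof}

For the rest of this section we fix a set~$S$ and a family of marked blocks as in Lemma~\ref{lem:pack}, and `block' and `port' refer to this family.
By~(i), there is more than one block.

\subsection{Connecting the blocks}

\begin{lemma}
\label{lem:trees}
For $i=1,2$, the induced subgraph $G[W_i]$ has a matching~$M_i$ that becomes a spanning tree on the set of blocks when every block is contracted.
\end{lemma}

\begin{proof}
We apply Lemma~\ref{lem:matching} to~$G[W_i]$, with one class for the $k$ ports of type~$i$ of each block.
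By Lemmas~\ref{lem:deg} and~\ref{lem:pack}~(ii), all degrees in~$G[W_i]$ are at most $\Delta:=2K^3\rho N$ and at least $\rho N/(2K^2)=8\Delta/k$.
Suppose for the sake of contradiction that the classes can be split into two nonempty \defi{sides} with fewer than $4\Delta$ edges between them.
We call these edges \defi{cut edges}.
A node of~$W_i$ is \defi{heavy} if it is incident with at least $\eta N/4$ cut edges, and \defi{light} otherwise.
There are only $\cO(1)$ heavy nodes.

Call a walk in~$G$ \defi{separated} if it has at most four nodes and its ends are light nodes on different sides.
We first observe that every separated walk~$\pi$ has at least $\eta N/3$ translates that contain a cut edge with two light ends.
Indeed, let $a,a'$ be the ends of~$\pi$.
At least $\eta N$ translates $\pi m$ lie in~$W_i$.
For fewer than $\eta N/2$ of them, $\{a,am\}$ or $\{a',a'm\}$ is a cut edge, and by disjointness only $\cO(1)$ of them contain a heavy node.
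Each of the others consists of light nodes and leads from one side to the other.

We now show that separated walks do not exist.
Suppose that $\pi$ is one, and let $a$ be its first node.
By the observation, there are $\Omega(N)$ moves~$m$ for which $\pi m$ contains a cut edge~$e_m$ with light ends.
Each $e_m$ is itself a separated walk, so there are $\Omega(N)$ moves~$m'$ for which $e_mm'$ is a cut edge.
A node of~$e_m$ has only $\cO(1)$ tiles that are not in~$a$.
So all but $\cO(1)$ of the moves~$m'$ use in~$e_m$ only tiles of~$a$, and we retain just these.
This leaves $\Omega(N^2)$ pairs $(m,m')$.

For such a pair, both $m$ and~$m'$ are available in~$a$.
Let $A$ and~$A'$ be the sets that they use, and let $x$ be an end of~$e_mm'$.
The move~$m$ removes~$A$, and the move~$m'$ removes~$A'$ and inserts no tile of~$a$.
Hence $A\cup A'\seq a\setminus x$.
As $a\setminus x$ has $\cO(1)$ tiles, (R2) shows that each cut edge arises from only $\cO(1)$ pairs.
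So there are $\Omega(N^2)$ cut edges, whereas $4\Delta=\cO(N)$, a contradiction.

Consequently, any two light nodes at distance at most~3 in~$G$ lie on the same side.
Every node of~$G$ has a light neighbor by Lemma~\ref{lem:pack}~(ii), and $G$ is connected.
It follows that all light nodes lie on the same side.
The other side therefore has $\cO(1)$ nodes, and it has at least~$k$, as it contains a class.
Each of these nodes is incident with at least $8\Delta/k-\cO(1)$ cut edges.
This gives at least $8\Delta-\cO(1)>4\Delta$ cut edges, a contradiction.
\end{proof}

A family of disjoint paths outside of~$W$ is \defi{attached} if each path is extended at both ends by an edge of~$G$ to a port of type 3, 4 or~5, and all of these ports are distinct.
Paths with a single node are allowed, and they are extended by two edges.

\begin{lemma}
\label{lem:absorb}
For any attached family of paths $\pi_1,\ldots,\pi_t$, $t\geq 0$, there is a cycle that contains these paths and whose remaining nodes are exactly the nodes of~$W$.
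This also holds if the paths contain auxiliary edges that are not in~$G$, and all other edges of the cycle then belong to~$G$.
\end{lemma}

\begin{proof}
Form a multigraph on the set of blocks, whose edges are the edges of~$M_1$ and the extended paths; the latter may be loops.
It is connected because of~$M_1$.
In a tree, every set of an even number of vertices is the set of odd-degree vertices of some subgraph.
We can therefore add a subset of~$M_2$ so that all degrees become even.
The resulting multigraph has an Euler tour.

The edges of the multigraph end at pairwise distinct ports, so every passage of the tour through a block determines a pair of its ports.
In each block these pairs are disjoint, and their number is at least~1 and at most $5k/2$.
As $d=30Kk$, Lemma~\ref{lem:link} provides a spanning linkage of these pairs in the block.
Replacing every passage by the corresponding path turns the tour into the desired cycle.
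\end{proof}

\subsection{Covering the remaining nodes}

Let $R$ be the set of nodes of~$G$ outside of $W\cup S$.

\begin{lemma}
\label{lem:cover}
The set~$R$ can be partitioned into an attached family of paths in~$G$, using only ports of type 3 and~4.
\end{lemma}

\begin{proof}
Put $\gamma:=5\varepsilon$ and $L:=\lceil 1/\gamma\rceil$.
By Lemma~\ref{lem:pack}~(i), every node~$v$ of~$G$ has $(1-p\pm 4\varepsilon)\deg(v)$ neighbors in~$R$.
We partition $R$ into \defi{layers} $R_1,\ldots,R_L$ such that every node~$v$ of~$G$ has
\begin{equation}
\label{eq:layer}
(1\pm\gamma)(1-p)\deg(v)/L
\end{equation}
neighbors in each layer.
To obtain such a partition, assign the nodes of~$R$ to layers independently and uniformly at random.
As $4\varepsilon/(1-p)<\gamma$, the Chernoff bound shows that \eqref{eq:layer} fails at~$v$ with probability $\exp(-\Omega(N))$.
This event shares variables with $\cO(N^2)$ others, so the local lemma applies.

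We define a bipartite graph with nonnegative edge weights.
One class consists of~$W_3$ and a copy~$u^+$ of each $u\in R$, and the other class consists of~$W_4$ and a copy~$u^-$ of each $u\in R$.
For adjacent nodes $u\in R_j$ and $v\in R_{j+1}$, we join $u^+$ to~$v^-$ by an edge of weight
\[ \frac{(1-2\gamma)L}{(1-p)\deg(u)}. \]
By Lemma~\ref{lem:deg}, the degrees of adjacent nodes have ratio $1+o(1)$.
So \eqref{eq:layer} shows that the total weight at~$u^+$ for $u\notin R_L$, and at~$u^-$ for $u\notin R_1$, lies between $1-4\gamma$ and~1.
At the remaining copies it is~0.
We now join $u^+$ to all neighbors of~$u$ in~$W_4$, and $u^-$ to all neighbors of~$u$ in~$W_3$.
The weight that is missing to a total of~1 at~$u^+$ or~$u^-$ is distributed equally among the new edges at this copy.

Consider a port $w\in W_4$.
By~\eqref{eq:layer}, it has at most $2\deg(w)/L\leq 2\gamma\deg(w)$ neighbors in~$R_L$, and each of them distributes weight~1.
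Each of its other neighbors in~$R$ distributes weight at most~$4\gamma$.
By Lemma~\ref{lem:pack}~(ii), every neighbor spreads its weight over at least $(1-o(1))\rho\deg(w)/2$ edges.
The total weight at~$w$ is therefore at most
\[
\frac{(2\gamma+4\gamma)\deg(w)}{(1-o(1))\rho\deg(w)/2}\leq\frac{13\gamma}{\rho}=\frac{65s^2p}{k}<1.
\]
The same calculation applies to $w\in W_3$, with $R_1$ in place of~$R_L$.

So the weights form a fractional matching with total weight~1 at all copies~$u^+$ and~$u^-$.
In a bipartite graph, every fractional matching is a convex combination of matchings.
Hence there is a matching that covers all copies.
It gives every $u\in R$ a successor in the next layer or in~$W_4$, and a predecessor in the previous layer or in~$W_3$, and it uses every port at most once.
Following successors cannot create a cycle, because the index of the layer increases.
We thus obtain the desired paths.
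\end{proof}

\section{Proof of Theorem~\ref{thm:general}}
\label{sec:general}

The ports of type~5 have not been used so far.
Every node has $\Omega(N)$ neighbors among them, so we can use them to attach any bounded number of further paths.

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Let $x$ and~$y$ be distinct nodes.
We apply Lemmas~\ref{lem:pack} and~\ref{lem:cover} with $S:=\{x,y\}$.
To the resulting paths we add an auxiliary edge $\{x,y\}$, attached to two ports of type~5.
Lemma~\ref{lem:absorb} gives a cycle through all nodes that contains this edge.
Removing the edge leaves a Hamilton path in~$G$ from~$x$ to~$y$.
So $G$ is Hamilton-connected.

To find cycles of a prescribed length~$\lambda$, we start afresh.
We fix an arbitrary block~$Y$ in the sense of Section~\ref{sec:blocks}, and we apply Lemma~\ref{lem:pack} with the node set of~$Y$ as~$S$.
Let $W$ and~$R$ be as in Section~\ref{sec:absorber}.
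We distinguish three ranges for~$\lambda$.

\smallskip
\emph{Long cycles: $|W|\leq\lambda\leq v(G)$.}
Take the paths from Lemma~\ref{lem:cover}, and add a Hamilton path of~$Y$, which exists by Lemma~\ref{lem:link}, attached to ports of type~5.
These paths cover all nodes outside of~$W$.
By omitting some of them and shortening at most one, we keep exactly $\lambda-|W|$ nodes.
We attach the new end of the shortened path to an unused port of type~5.
Lemma~\ref{lem:absorb} gives a cycle of length~$\lambda$.

\smallskip
\emph{Intermediate cycles: $\lambda_0\leq\lambda\leq|W|$ for a suitable constant $\lambda_0=\lambda_0(K)$.}
We first show that two nodes $a,a'\in R$ at distance at most~3 in~$G$ have distance at most~5 in~$G[R]$.
A shortest path~$\pi$ between them has $\deg(a)-\cO(1)$ disjoint translates.
A translate that meets $W\cup S$ contains a neighbor in $W\cup S$ of one of the at most four nodes of~$\pi$.
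By Lemmas~\ref{lem:deg} and~\ref{lem:pack}~(i), this happens for at most $8p\deg(a)$ translates.
So some translate lies in~$R$, and it yields a walk of length at most~5 from~$a$ to~$a'$ in~$G[R]$.
Every node of~$G$ has a neighbor in~$R$.
Replacing the inner nodes of a path by such neighbors, we see that $G[R]$ is connected, and that nodes of~$R$ at distance~$j$ in~$G$ have distance at most~$5j$ in~$G[R]$.

By Lemma~\ref{lem:lengths}~(ii), there are nodes $x,y$ of~$Y$ that are joined within~$Y$ by paths of all lengths from~$K$ to $K+5$.
Lemma~\ref{lem:absorb} with $t=0$ gives a Hamilton cycle in~$G[W]$.
Hence $G[W]$ has a Hamilton path $w_1,\ldots,w_{|W|}$ that starts at a neighbor of~$x$.
Choose a neighbor $y'\in R$ of~$y$, and a neighbor $u_i\in R$ of each~$w_i$.
Let $D_i$ be the distance between $u_i$ and~$y'$ in~$G[R]$.
We go along $x,w_1,\ldots,w_i,u_i$, continue along a shortest path in~$G[R]$ to~$y'$, and end at~$y$.
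This is a path of length
\[ f(i):=i+D_i+2 \]
that meets~$Y$ only in its ends.

The nodes $u_i$ and~$u_{i+1}$ have distance at most~3 in~$G$, so $f(i+1)\leq f(i)+6$.
The nodes $u_1$ and~$y'$ have distance at most $K+3$ in~$G$, so $f(1)\leq 5K+18$.
Furthermore, $f(|W|)>|W|$.
Put $\lambda_0:=6K+18$.
Given $\lambda$ with $\lambda_0\leq\lambda\leq|W|$, let $i$ be the largest index with $f(i)\leq\lambda-K$.
Then $i<|W|$, and hence $K\leq\lambda-f(i)\leq K+5$.
A path of length $\lambda-f(i)$ in~$Y$ closes a cycle of length~$\lambda$.

\smallskip
\emph{Short cycles: $\lambda<\lambda_0$.}
Let $H$ be a site with a cycle of odd length~$g$ that is available in some state.
As in Section~\ref{sec:blocks}, we can add $d$ moves to obtain a copy of $H\cart Q_d$ in~$G$.
Since $2^d\geq\lambda_0$, Lemma~\ref{lem:lengths}~(i) provides all remaining even lengths $\lambda\geq 4$ and odd lengths $\lambda\geq g$.
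\end{proof}

\section{Triangulations of point sets}
\label{sec:points}

Let $P$ and~$E$ be as in Theorem~\ref{thm:constr}.
From now on we identify a triangulation with its set of triangles.
Its \defi{dual graph} has these triangles as vertices, two of them being adjacent if they share a side.
A set of triangles is \defi{connected} if it induces a connected subgraph of the dual graph.
Let $K_0$ be the constant from Lemma~\ref{lem:sep}.

\subsection{Pentagons in small regions}

A given triangulation need not have three triangles that form a convex pentagon.
The next lemma shows that there are nevertheless many small regions in which such a pentagon fits.

\begin{lemma}
\label{lem:pent}
Let $N\geq 180$, and let $T$ be a node of~$\cG(P,E)$.
There are at least $N/(6K_0)$ pairwise disjoint connected sets $X\seq T$ with at most $K_0$ triangles each, such that the union of the triangles of~$X$ contains an empty convex pentagon of~$P$ whose interior is disjoint from all edges of~$E$.
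\end{lemma}

\begin{proof}
The dual graph of~$T$ is planar and has fewer than $2N$ vertices.
By Lemma~\ref{lem:sep}, we can delete at most $N/500$ triangles so that all remaining components have at most $K_0$ triangles.
Let $E_0$ consist of the sides of the deleted triangles and the edges of~$E$.
These are edges of~$T$, and
\[ |E_0|\leq 3N/500+N/100\leq N/60. \]
In the original dual graph, remove all adjacencies across edges of~$E_0$, and call the resulting components \defi{regions}.
Every region is a connected set of at most $K_0$ triangles.

By Lemma~\ref{lem:trap}, the convex hull of~$P$ is covered by at most $N/20+1$ closed convex cells whose interiors avoid the edges of~$E_0$.
Call a cell \defi{full} if it contains at least 10 points of~$P$.
The other cells together contain at most $9(N/20+1)\leq N/2$ points.
So at least $N/2$ points lie in full cells.

Consider a full cell~$Z$, and let $C$ be the convex hull of $P\cap Z$.
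The interior of~$C$ avoids the edges of~$E_0$.
Any two triangles of~$T$ that meet the interior of~$C$ can be joined by a segment in this interior that passes through no point of~$P$, and so they lie in the same region~$X$.
It follows that $C$ is covered by the triangles of~$X$, and that all points of $P\cap Z$ are corners of these triangles.
By Lemma~\ref{lem:harborth}, $P\cap Z$ has an empty convex pentagon.
It is also empty with respect to~$P$, because $Z$ is convex.
As it lies in~$C$, the region~$X$ has the required property.

The triangles of a region have at most $3K_0$ corners in total.
Hence at least $N/(6K_0)$ different regions arise in this way.
\end{proof}

\subsection{Proofs of Theorems~\ref{thm:ham}, \ref{thm:spectrum} and~\ref{thm:constr}}

\begin{proof}[Proof of Theorem~\ref{thm:constr}]
We define a flip system whose tiles are the empty triangles of~$P$, and whose states are the nodes of~$\cG(P,E)$.
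For every empty convex quadrangle that has neither diagonal in~$E$, its two triangulations form a move.
The flip graph of this system is~$\cG(P,E)$, and it is connected by Lemma~\ref{lem:conn}.

Let $X$ be a connected set of at most $K_0$ triangles of a state~$T$.
Let $H_X$ be the graph on all sets of triangles that can be reached from~$X$ by a sequence of moves, each applied to two triangles of the current set, with these moves as edges.
This graph does not depend on~$T$.
Each of its vertices~$X'$ is a connected set of $|X|$ triangles of a state, it covers the same area as~$X$, and it satisfies $H_{X'}=H_X$.
As sites we take all graphs~$H_X$ that are not bipartite.

We check that this system is $(K,N)$-rich for an absolute constant~$K$.
A state has fewer than $2N$ triangles, and all triangles that occur in a site have their corners among a set of at most $3K_0$ points.
This gives~(R1).
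In a state, each triangle is used by at most three moves.
An available site is determined by the connected set of at most $K_0$ triangles that it uses.
As the dual graph has maximum degree at most~3, each triangle lies in a bounded number of such sets.
This gives~(R2).

For~(R3), let $T$ be a state and let $X\seq T$ be one of the sets from Lemma~\ref{lem:pent}.
Let $E'$ consist of~$E$, the edges of the convex hull, and the sides of the triangles in $T\setminus X$.
Every node of~$\cG(P,E')$ contains all triangles of $T\setminus X$, and the flips in~$\cG(P,E')$ are exactly the moves applied to two of the other triangles.
As $\cG(P,E')$ is connected by Lemma~\ref{lem:conn}, the map $X'\mapsto(T\setminus X)\cup X'$ is an isomorphism from~$H_X$ onto~$\cG(P,E')$.

The pentagon from Lemma~\ref{lem:pent} is covered by the triangles of~$X$, so its interior avoids the edges of $E'\setminus E$ as well as those of~$E$.
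In particular, its sides cross no edge of~$E'$, and we can extend $E'$ and these sides to a triangulation of~$P$.
Retriangulating the pentagon in all five ways gives a 5-cycle in~$\cG(P,E')$.
Hence $H_X$ is a site that contains a 5-cycle.
Different sets~$X$ cover different areas, so at least $N/(6K_0)$ sites are available in~$T$, which gives~(R3).

The result now follows from Theorem~\ref{thm:general} with $g=5$.
\end{proof}

\begin{proof}[Proofs of Theorems~\ref{thm:ham} and~\ref{thm:spectrum}]
We apply Theorem~\ref{thm:constr} with $E=\emptyset$.
It only remains to note that $\cG(P)$ has no 3-cycle.
Let $T_1$ and~$T_2$ be obtained from~$T$ by flipping distinct edges $e_1$ and~$e_2$.
Then $T_1$ contains~$e_2$ and an edge that crosses~$e_1$, whereas $T_2$ contains neither of these two edges.
So $T_1$ and~$T_2$ are not adjacent.
\end{proof}

\section{Proof of Theorem~\ref{thm:twist}}
\label{sec:twist}

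Following~\cite{AMV24}, a triangle of a colorful triangulation has \defi{type~0} if its corners are red, blue, green in counterclockwise order, and \defi{type~1} otherwise.
Adjacent triangles have different types.
We color the polygon in counterclockwise order, so every boundary edge, except possibly the one between the last and the first corner, lies in a triangle of type~0.
Consequently, all triangles of type~1 have three neighbors, with at most one exception, and there is no exception if $N$ is divisible by~3.

The graph~$\cH_9$ has 9 nodes, and it is connected~\cite{AMV24}.
Each of its nodes has six diagonals and hence two triangles of type~1, and only these two triangles have three neighbors.
Therefore, $\cH_9$ is a 9-cycle.

\begin{proof}[Proof of Theorem~\ref{thm:twist}]
We take the triangles as tiles, the colorful triangulations as states, and the twists as moves, each of which exchanges four triangles for four others.
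For any nine corners of the polygon whose colors are periodically red, blue, green in counterclockwise order, we take the copy of~$\cH_9$ on these corners as a site.
Moves and sites use connected sets of four and seven triangles, respectively, so (R1) and~(R2) hold with an absolute constant.

For~(R3), fix a state.
Each of its $N-3$ diagonals lies in a triangle of type~1, so there are at least $(N-3)/3$ such triangles.
Call two of them \defi{close} if they have a common neighbor.
As the dual graph is connected, this relation defines a connected graph on the triangles of type~1, and its maximum degree is at most~6.
So there are at least $(N-3)/3-7$ close pairs in which both triangles have three neighbors.
Such a pair and its five neighbors triangulate a 9-gon, all of whose sides lie in triangles of type~0.
The corners of this 9-gon are thus colored periodically, and we obtain an available site.
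Different pairs give different sites, which proves~(R3).

As $\cH_N$ is connected~\cite{AMV24,DSN26}, Theorem~\ref{thm:general} applies.
\end{proof}

\section{Open questions}
\label{sec:open}

Our proofs give no information about point sets of moderate size.
What is the smallest~$N_0$ such that $\cG(P)$ has a Hamilton cycle for all sets~$P$ of at least $N_0$ points in general position?
Likewise, it remains to determine the cycle spectrum of~$\cG_N$, and to decide whether $\cH_N$ is Hamiltonian, for the finitely many values of~$N$ that are not covered here.

The Hamilton cycles that we construct depend on matchings in graphs of exponential size.
Can a Hamilton path in~$\cG(P)$ be traversed with polynomial delay and polynomial memory?
For points in convex position there is an efficient algorithm~\cite{LRR93}.

If triangulations may omit interior points, and if inserting or removing a point of degree~3 also counts as a flip, then one obtains the \defi{bistellar flip graph}, which is $(N-3)$-connected~\cite{WW22}.
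Is it Hamiltonian?
Theorem~\ref{thm:general} does not apply directly, since a triangle that contains many unused points violates~(R2).

Finally, point sets without empty convex pentagons, such as rectangular grids, have bipartite flip graphs~\cite{Epp10}, so they have no sites at all.
For which grids does the flip graph have a Hamilton path or cycle?

\end{document}
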